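# Hyperfiniteness of cubical boundary actions and of amenable actions of coarse median groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every proper action on a CAT(0) cube complex of bounded degree induces a hyperfinite equivalence relation on the Roller boundary. We also prove that every topologically amenable action of a cubulated group, a hyperbolic group or a mapping class group on a σ-compact Polish space is hyperfinite. The method also applies to cocompact lattices in semisimple Lie groups acting on the Furstenberg boundary.

## 1. Introduction

A Borel action of a countable group is *hyperfinite* if its orbit relation is an increasing union of Borel equivalence relations with finite classes. Huang, Sabok and Shinko [HSS] proved that if a hyperbolic group acts geometrically on a CAT(0) cube complex, then its action on the Gromov boundary is hyperfinite.

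### Previous results

This theorem has been extended in three directions.

* **Without cubulation.** Marquis and Sabok [MS] proved it for all hyperbolic groups. Naryshkin and Vaccaro [NV1] strengthened the conclusion to finite Borel asymptotic dimension. There are also results for certain non-proper hyperbolic spaces [PS, Ka, Oy1], which we do not address.
* **Without hyperbolicity.** Here the Roller boundary replaces the Gromov boundary. Oyakawa proved hyperfiniteness for virtually special actions with finitely many hyperplane orbits [Oy2]. Using [SWY], he also proved it for actions on finite products of bounded-degree trees in which every geodesic ray has the same pointwise stabilizer as one of its initial segments [Oy3].
* **Beyond boundary actions.** Naryshkin and Vaccaro [NV2] proved that free, topologically amenable actions of virtually free groups on σ-compact Polish spaces are hyperfinite. Their argument uses treeability.

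### New results

Our first theorem requires no hyperbolicity, cocompactness, specialness or product structure.

**Theorem A.** *Let a countable group $G$ act by automorphisms on a CAT(0) cube complex $X$ of bounded vertex degree. Suppose that vertex stabilizers are finite or, more generally, have finite orbits on the Roller boundary $\partial_R X$. Then $G\curvearrowright\partial_R X$ is hyperfinite. If $G$ is finitely generated and vertex stabilizers are finite, this action has finite Borel asymptotic dimension.*

This covers every geometric action on a CAT(0) cube complex. It also contains the theorem of [Oy3] quoted above. Indeed, each $\xi\in\partial_RX$ is the limit of a geodesic ray from any given vertex $v$, and the pointwise stabilizer of an initial segment has finite index in $G_v$.

Our second theorem treats all amenable actions at once. A continuous action $\Gamma\curvearrowright Z$ on a Polish space is *topologically amenable* if, for every compact $A\subseteq Z$, finite $F\subseteq\Gamma$ and $\varepsilon>0$, there is a continuous $\eta\colon Z\to\operatorname{Prob}(\Gamma)$ with
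$$\|\eta(gz)-g\eta(z)\|_1\le\varepsilon\qquad(z\in A,\ g\in F).\tag{1}$$

**Theorem B.** *Let $G$ be a finitely generated group of finite asymptotic dimension with an equivariant coarse median of finite rank.*

1. *Every topologically amenable action of $G$ on a compact metrizable space has finite Borel asymptotic dimension.*
2. *Every topologically amenable action of any subgroup $\Gamma\le G$ on a σ-compact Polish space is hyperfinite.*

Coarse medians are recalled in Section 5. The hypotheses on $G$ hold for:

* hyperbolic groups [Bo1, BD];
* groups acting geometrically on CAT(0) cube complexes [Wr];
* mapping class groups of finite-type surfaces [Bo1, BBF];
* all hierarchically hyperbolic groups [BHS1, BHS2].

The actions need not be free. Boundary actions of hyperbolic groups are topologically amenable [Ad], so Theorem B contains the main theorems of [HSS], [MS] and [NV1].

A continuous action on a Polish space is topologically amenable exactly when its stabilizers are amenable and it is *measure-hyperfinite*, that is, hyperfinite on a conull set for every Borel probability measure [FKSV, Appendix A]. Whether measure-hyperfiniteness always implies hyperfiniteness is a long-standing open problem. We obtain the following case.

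**Corollary.** *Let $\Gamma$ be a subgroup of a group as in Theorem B. A continuous action of $\Gamma$ with amenable stabilizers on a σ-compact Polish space is hyperfinite if and only if it is measure-hyperfinite.*

The method is not limited to median geometry.

**Theorem C.** *Let $\mathsf G$ be a connected semisimple Lie group with finite centre and no compact factors, $\mathsf P$ a minimal parabolic subgroup, and $\Gamma$ a cocompact lattice. Then $\Gamma\curvearrowright\mathsf G/\mathsf P$ has finite Borel asymptotic dimension and is hyperfinite.*

In rank one this follows from [MS, NV1]. I know of no earlier proof in higher rank.

### Method and credits

Section 2 runs the usual greedy marker construction (compare [JKL, CJMST]) inside doubling subsets of an orbit. This works if nearby points use only boundedly many different subsets. Section 3 achieves that using ordinary asymptotic dimension. It is inspired by the long thin covers of [BLR, KR] and uses the saturation argument from the finite union theorem in [BD].

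Section 4 uses a variant of Niblo and Reeves's normal cube paths, and the interval embedding of [BCGNW]. Section 5 uses Bowditch's hulls [Bo3] and a majority vote, in the spirit of the orientations of trees in [NV2].

## 2. Local models

Balls $B(x,r)$ and neighbourhoods $\mathcal N_r(S)$ are closed. A subset of a metric space is **$(b,r)$-thin** if it does not contain $b+1$ points whose pairwise distances all lie in $(r,4r]$.

Let $\rho$ be a Borel metric on a standard Borel space. We allow the value $\infty$ and assume that balls of finite radius are finite. We write $\operatorname{asdim}_B\le n$ if for every $R$ there is a Borel equivalence relation with uniformly bounded classes such that each $R$-ball meets at most $n+1$ classes. For an action of a finitely generated group, $\rho$ is the Schreier graph metric. Subsets carry the restricted metric.

We use two known results.

* **(F1)** [CJMST, Theorems 1.7 and 7.3] If $\rho$ has finite Borel asymptotic dimension, then $E_\rho=\{\rho<\infty\}$ is hyperfinite. If $\rho_1\ge\rho_2\ge\cdots$ each have finite Borel asymptotic dimension, then $\bigcup_jE_{\rho_j}$ is hyperfinite.
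* **(F2)** [KST] A Borel graph of bounded degree has a proper Borel colouring with finitely many colours.

Let a countable group $G$ act on a connected graph $X$ of bounded degree. We identify $X$ with its vertex set, with path metric $d$. Let $Z$ be a standard Borel $G$-space on which each vertex stabilizer has finite orbits.

Then $Y=G\backslash(X\times Z)$ is standard Borel, being a countable disjoint union of spaces $G_v\backslash Z$. The edges of $X$ induce a Borel graph of bounded degree on $Y$, in which
$$B([v,\xi],R)=\{[u,\xi]:u\in B(v,R)\}.$$

Let $W\subseteq X\times Z$ be invariant and Borel. When $\xi$ is fixed we omit it from the notation, and we write $W_R(v)=\{u\in B(v,R):(u,\xi)\in W\}$.

**Proposition 2.1.** *Suppose there are integers $a,b$ with the following property. For every integer $R\ge1$ there is an integer $r\ge 1$ such that, for every integer $\ell\ge1$, there are equivariant Borel maps $p\colon W\to X$ and $Q\colon W\to2^X$ with $\sup d(v,p(v,\xi))<\infty$ that satisfy, for all $(v,\xi)\in W$:*

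1. *$p(v)\in Q(v)$;*
2. *$d(p(u),p(v))\le r$ for all $u\in W_R(v)$;*
3. *the sets $Q(u)\cap B(p(v),\ell)$, for $u\in W_R(v)$, take at most $a$ values;*
4. *$Q(v)$ is $(b,r)$-thin.*

*Then $\operatorname{asdim}_B(G\backslash W)\le ab-1$.*

*Proof.* Fix $R$ and the corresponding $r$. By (F2) there is a Borel colouring $Y\to\{1,\dots,k\}$ in which distinct points at distance at most $r$ have different colours. Put $\ell=(k+2)r$ and take the corresponding $p,Q$.

Fix $\xi$, and give $z\in X$ the colour of $[z,\xi]$. For $S\subseteq X$, define $M(S)\subseteq S$ by recursion on the colour: a point $z\in S$ belongs to $M(S)$ unless some point of $M(S)$ of smaller colour lies within $r$ of it. Then:

* every point of $S$ is within $r$ of $M(S)$;
* two points of $M(S)$ within distance $r$ have the same colour, hence the same image in $Y$;
* whether $z\in M(S)$ depends only on $S\cap B(z,kr)$.

Fix a Borel linear order on $Y$ and define
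$$\varphi([v,\xi])=\min\{[z,\xi]:z\in M(Q(v))\cap B(p(v),r)\}.$$
This finite set is nonempty by condition 1. By equivariance, $\varphi$ is a well-defined Borel map. It moves points a bounded distance, so its fibres are uniformly bounded.

For $u\in W_R(v)$, condition 2 shows that $\varphi([u,\xi])$ is the image of a point of
$$M(Q(u))\cap B(p(v),2r).$$
By condition 3 there are at most $a$ such sets. In each of them, points with distinct images in $Y$ are at a distance in $(r,4r]$. So each has at most $b$ images, by condition 4. Thus every $R$-ball of $G\backslash W$ meets at most $ab$ fibres of $\varphi$. ∎

## 3. A criterion for groups of finite asymptotic dimension

In this section $G$ is finitely generated, with a left-invariant word metric $d$, and $\operatorname{asdim}G\le n$. We use the following standard form of this hypothesis. For all $R,D$ there are families $\mathcal U_0,\dots,\mathcal U_n$ of uniformly bounded sets such that distinct members of one family are more than $D$ apart, and every $R$-ball lies in a member of some family.

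**Lemma 3.1.** *For every $R$ and every nonempty finite $F\subseteq G$, there are partitions $\mathcal P_0,\dots,\mathcal P_n$ of $G$ into uniformly bounded sets with the following property. For every $x\in G$ there is an $i$ such that, for all $g\in F$, the ball $B(x,R)$ lies in a single class of $g\mathcal P_i$.*

*Proof.* Start with all $\mathcal P_i$ equal to the partition into singletons. Process the finitely many tuples $\tau=(g_0,\dots,g_n)\in F^{n+1}$ in turn.

Suppose the current classes have diameter at most $D$. Choose families $\mathcal U_0^\tau,\dots,\mathcal U_n^\tau$ as above for $R,D$. For each $i$ and each $U\in\mathcal U_i^\tau$, merge all classes of $\mathcal P_i$ that meet $g_i^{-1}U$. A current class meets at most one such set, so the new classes are again uniformly bounded.

Suppose the final partitions fail at $x$. For each $i$, choose $g_i\in F$ such that $B(x,R)$ lies in no class of $g_i\mathcal P_i$, and put $\tau=(g_0,\dots,g_n)$. Then $B(x,R)\subseteq U$ for some $i$ and some $U\in\mathcal U_i^\tau$. By construction $U$ lies in a class of $g_i\mathcal P_i$, a contradiction. ∎

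**Theorem 3.2.** *Let $Z$ be a standard Borel $G$-space and let $A\subseteq Z$ be Borel. Suppose there are positive integers $L,b,r_0$ such that, for every $N$, there is an equivariant Borel map $p\colon G\times Z\to G$ with $\sup d(v,p(v,\xi))<\infty$ that satisfies, whenever $v^{-1}\xi\in A$:*

* *(a) $d(p(u,\xi),p(v,\xi))\le L\,d(u,v)$ for all $u\in B(v,N)$;*
* *(b) $\{p(u,\xi):u\in B(v,N)\}$ is $(b,r)$-thin for all $r\ge r_0$.*

*Then $\operatorname{asdim}_B(A)\le(n+1)b-1$.*

*Proof.* We apply Proposition 2.1 to the Cayley graph, with $W=\{(v,\xi):v^{-1}\xi\in A\}$. The map $[v,\xi]\mapsto v^{-1}\xi$ identifies $G\backslash W$ isometrically with $A$.

Given $R$, put $r=\max(r_0,LR)$. Given $\ell$, apply Lemma 3.1 with radius $2R$ and $F=B(1,\ell+r)$. Choose $N\ge R$ bounding the diameters of all classes of the $\mathcal P_i$, and take $p$ for this $N$. Define
$$Q_i(v)=\{z\in G:\ z=p(v')\text{ for some }v'\text{ in the }z\mathcal P_i\text{-class of }v\}.$$
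Then $p(v)\in Q_i(v)\subseteq p(B(v,N))$.

Let $i(v)$ be the least $i$ such that $B(v,2R)$ lies in a single class of $z\mathcal P_i$ for every $z\in B(p(v),\ell+r)$. It exists by Lemma 3.1 with $x=p(v)^{-1}v$. Put $Q(v)=Q_{i(v)}(v)$. This map is Borel and equivariant, and conditions 1, 2 and 4 hold.

For condition 3, let $u,u'\in W_R(v)$ satisfy $i(u)=i(u')=i$, and let $z\in B(p(v),\ell)$. Then $z\in B(p(u),\ell+r)$ and $u'\in B(u,2R)$, so $u$ and $u'$ have the same $z\mathcal P_i$-class. Hence $z\in Q(u)$ if and only if $z\in Q(u')$. So condition 3 holds with $a=n+1$. ∎

## 4. Proof of Theorem A

Let $n$ be the dimension of $X$. It is finite, and we may assume $n\ge1$. We regard halfspaces as sets of vertices. The distance between two vertices is the number of hyperplanes separating them, and at most $n$ hyperplanes pairwise cross.

A point $\xi$ of the Roller compactification is a choice of one side of each hyperplane such that any two chosen halfspaces intersect. Such a choice is upward closed. If it differs from the choice given by a vertex on only finitely many hyperplanes, it is itself given by a vertex. The remaining points form $\partial_RX$.

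We verify the hypothesis of Proposition 2.1 for $W=X\times\partial_RX$, with $a=2^n$ and $b=9^n$. All constructions below are canonical, hence equivariant, and are Borel in $\xi$. Fix $\xi$.

### Intervals

Put $P(v)=\{h\in\xi:v\notin h\}$. Two members of $P(v)$ intersect, and so do their complements. So they are nested or their hyperplanes cross. Thus antichains in $P(v)$ have at most $n$ elements. By Dilworth's theorem, $P(v)$ can be partitioned into $n$ chains.

Let $I(v)=\bigcap\{h\in\xi:v\in h\}$. Send $z\in I(v)$ to the vector that counts, in each chain, the halfspaces containing $z$. Every hyperplane separating two points of $I(v)$ bounds a member of $P(v)$. So this is an isometric embedding into $(\mathbb Z^n,\ell^1)$. Comparing volumes of balls of radii $r/2$ and $9r/2$ in $\mathbb R^n$ shows that
$$I(v)\text{ is }(9^n,r)\text{-thin for every }r>0.\tag{2}$$

### Moving towards $\xi$

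If $h\subsetneq k$ belong to $P(v)$, then $d(v,k)<d(v,h)$. Indeed, the last edge of a shortest path from $v$ to $h$ crosses only the hyperplane of $h$, so it starts in $k$. Consequently,
$$\#\{h\in\xi:d(v,h)=s\}\le n\qquad(s\ge1).\tag{3}$$

Starting from the choice given by $v$, switch to $h$ for every $h\in P(v)$ with $d(v,h)\le s$. The result is consistent. To see this, suppose such an $h$ is disjoint from a halfspace $k\ni v$. Then $h\subseteq k^c$, so $k^c\in P(v)$ and $d(v,k^c)\le s$, and we have also switched to $k^c$.

We obtain a vertex $v_s$ with $d(v,v_s)\le ns$, characterized by
$$v_s\in h\iff d(v,h)\le s\qquad(h\in\xi).\tag{4}$$
Suppose $d(u,v)\le R$. A halfspace $h\in\xi$ containing $u_s$ but not $v_s$ satisfies $s<d(v,h)\le s+R$. By (3) and symmetry,
$$d(u_s,v_s)\le2nR.\tag{5}$$

### The local models

Given $R$, put $r=2nR$. Given $\ell$, put $w=\ell+r$ and $T=7w^2R$. Define $p(v)=v_{2T}$ and
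$$\alpha_v(h)=\sum_{k\in\xi,\ k\subseteq h}\max\{0,\,2T-d(v,k)\}\qquad(h\in\xi),$$
$$Q(v)=\bigcap\{h\in\xi:\alpha_v(h)\ge T\}.$$
By (4), a nonzero term of $\alpha_v(h)$ has $p(v)\in k\subseteq h$. So there are at most $d(p(v),h^c)$ nonzero terms. The term with $k=h$ is a largest one.

If $\alpha_v(h)>0$ then $p(v)\in h$, which gives condition 1. Condition 2 is (5). If $v\in h\in\xi$ then $\alpha_v(h)\ge2T$. Hence $Q(v)\subseteq I(v)$, and condition 4 follows from (2).

For condition 3, fix $v$. Only those $h\in\xi$ whose complement meets $B(p(v),\ell)$ matter. For such an $h$ and any $u\in B(v,R)$, we have $d(p(u),h^c)\le w$. So $\alpha_u(h)$ has at most $w$ nonzero terms, and
$$|\alpha_u(h)-\alpha_v(h)|\le2wR.$$
Call such an $h$ *undecided* if $\alpha_u(h)\ge T$ for some but not all $u\in B(v,R)$. In that case
$$|\alpha_v(h)-T|\le2wR.\tag{6}$$
In particular $\alpha_v(h)<2T$, so $h\in P(v)$. Moreover, the term $k=h$ of $\alpha_v(h)$ is at least $(T-2wR)/w\ge5wR$.

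If $h\subsetneq h'$ were both undecided, we would therefore have $\alpha_v(h')\ge\alpha_v(h)+5wR$, contradicting (6). So the undecided halfspaces form an antichain in $P(v)$, and there are at most $n$ of them. The set $Q(u)\cap B(p(v),\ell)$ is determined by which of them satisfy $\alpha_u(h)\ge T$. This proves condition 3 with $a=2^n$.

### Conclusion

By Proposition 2.1, $\operatorname{asdim}_B(Y)<18^n$. By (F1), the connectedness relation of $Y$ is hyperfinite. For a fixed vertex $o$, the map $\xi\mapsto[o,\xi]$ is a finite-to-one Borel reduction of the orbit relation on $\partial_RX$ to this relation. So the orbit relation is hyperfinite.

Suppose $G$ is finitely generated and stabilizers are finite. Then the word length of $g$ and $d(o,go)$ are each bounded in terms of the other. Pulling back equivalence relations along the same map gives $\operatorname{asdim}_B(G\curvearrowright\partial_RX)<18^n$. ∎

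## 5. Proof of Theorem B

### 5.1. Coarse medians and hulls

Following [Bo1], a *coarse median of rank at most $\nu$* on $G$ is a map $m\colon G^3\to G$ with two properties.

* It is $K$-Lipschitz in each variable, for some $K\ge1$.
* For every $k$ there is a constant $e(k)$ as follows. For each $S\subseteq G$ with $|S|\le k$, there are a finite median algebra $\Pi$ of rank at most $\nu$ and a map $\iota\colon\Pi\to G$ such that $S\subseteq\mathcal N_{e(k)}(\iota\Pi)$ and $\iota$ preserves medians up to error $e(k)$.

Such a $\Pi$ is the vertex set of a finite CAT(0) cube complex of dimension at most $\nu$. We assume $\nu\ge1$.

The coarse median is *equivariant* if $d(gm(x,y,z),m(gx,gy,gz))$ is uniformly bounded. Replacing $m$ by $x\,m(1,x^{-1}y,x^{-1}z)$, we assume that it is exactly equivariant.

Write $x\approx y$ if $d(x,y)$ is bounded by a constant depending only on $(G,d,m)$. By the two axioms, each fixed identity of median algebras holds in $G$ up to $\approx$. We use symmetry, the identities $m(x,x,y)=x$ and $m(x,y,m(x,y,z))=m(x,y,z)$, and
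$$m(x,y,m(z,z',z''))=m(m(x,y,z),m(x,y,z'),z''),\tag{7}$$
$$m(z,u,y)=u\quad\text{for }u=m(z,m(z,y,g),x).\tag{8}$$

We need one result about asymptotic cones.

* **(F3)** [Bo2, Theorem 6.9; see also Ze, Proposition 3.3] Every asymptotic cone of $G$ has a median metric $\sigma$ that is bi-Lipschitz equivalent to the limit metric and whose median is the limit of $m$.

Thus $m(x,y,z)$ lies $\sigma$-between any two of $x,y,z$. The metric $\sigma$ is complete, since asymptotic cones are complete.

Define
$$J(S)=S\cup\{m(x,y,z):x,y\in S,\ z\in G\},\qquad H(S)=J^\nu(S),$$
and $[x,y]=\{m(x,y,z):z\in G\}$. Call $C$ *$\lambda$-convex* if $J(C)\subseteq\mathcal N_\lambda(C)$.

**Lemma 5.1** (compare [Bo3]). *There are constants $\lambda,K'$ such that:*

* *(a) all singletons, all $[x,y]$ and all $H(S)$ are $\lambda$-convex;*
* *(b) if $C$ is $\lambda$-convex, then $H(\mathcal N_t(C))\subseteq\mathcal N_{K'(t+1)}(C)$;*
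* *(c) if $z\in\mathcal N_t(H(B(x,t)\cup B(y,t)))$, then $d(m(x,y,z),z)$ is bounded in terms of $t$.*

*Proof.* (a) For singletons use $m(x,x,y)=x$, and for intervals use (7).

Next we show that in a finite median algebra $\Pi$ of rank at most $\nu$, the set $J^\nu(S')$ is the convex hull of $S'$. Let $z$ lie in the hull. Let $\Delta(x)$ be the set of hyperplanes adjacent to $z$ that separate $z$ from $x$. These pairwise cross, so $|\Delta(x)|\le\nu$. Also $\Delta(m(x,y,z))=\Delta(x)\cap\Delta(y)$, and $\Delta(x)$ is empty only for $x=z$. Since $\bigcap_{x\in S'}\Delta(x)=\emptyset$, some $x_0,\dots,x_\nu\in S'$ already give an empty intersection. Then
$$z=m(\cdots m(m(x_0,x_1,z),x_2,z)\cdots,x_\nu,z)\in J^\nu(S').$$

Now a point $y\in J^{\nu+1}(S)$ is the value of a median expression of bounded size in points of $S$ and auxiliary points. Approximate these points by some $\Pi$. We get $y\approx\iota y'$ with $y'\in J^{\nu+1}(S')=J^\nu(S')$, where $\iota S'$ lies in a bounded neighbourhood of $S$. Transferring the shorter expression back to $G$ puts $y$ boundedly close to $H(S)$.

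(b) Iterate the inclusion $J(\mathcal N_t(C))\subseteq\mathcal N_{2Kt+\lambda}(C)$.

(c) The points $x,y$ are boundedly close to $[x,y]$. By (b), the distance from $z$ to $[x,y]$ is bounded in terms of $t$. Now use $m(x,y,m(x,y,z'))\approx m(x,y,z')$. ∎

Let $\mathcal C$ be the family of nonempty **finite** $\lambda$-convex subsets of $G$. It is countable and $G$-invariant. By (a) and (b), it contains $H(S)$ for every nonempty finite $S$.

### 5.2. A Helly property and two packing bounds

For hierarchically hyperbolic spaces, a result like the next one appears in [HHP].

**Lemma 5.2.** *There is $\kappa$ such that, for every family of pairwise intersecting members of $\mathcal C$, some point lies within $\kappa$ of all its members.*

*Proof.* First we find a constant $\kappa_k$ for families $C_1,\dots,C_k$. Take $\kappa_1=\kappa_2=0$. For $k\ge3$ and $i=1,2,3$, choose $x_i$ within $\kappa_{k-1}$ of every $C_j$ with $j\ne i$. Each $C_j$ is close to two of these three points, hence to $m(x_1,x_2,x_3)$. This gives $\kappa_k$.

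Suppose the lemma fails. Then there are pairwise intersecting families $\mathcal F_j$ with
$$D_j=\min_x\max_{C\in\mathcal F_j}d(x,C)\longrightarrow\infty.$$
Each $D_j$ is finite, because any one member is finite and meets all the others. Let $x_j$ attain the minimum. The set $B_j=H(B(x_j,D_j))$ meets every member of $\mathcal F_j$ and lies in $B(x_j,K'(D_j+1))$.

Take an asymptotic cone with base point $o=(x_j)$ and scales $D_j$. The sequence $(B_j)$ has a bounded closed convex limit set $B$. Each sequence $(C_j)$ with $C_j\in\mathcal F_j$ has a closed convex limit set. Let $\mathcal E$ consist of the intersections of $B$ with finitely many of these limit sets. By the first paragraph, every member of $\mathcal E$ is nonempty.

Put $s=\sup_{E\in\mathcal E}\sigma(o,E)<\infty$. Suppose $\sigma(o,E)\ge s-\varepsilon$ and $x,y\in E\cap B_\sigma(o,s+\varepsilon)$. Since $m(x,y,o)\in E$,
$$\sigma(x,y)=\sigma(o,x)+\sigma(o,y)-2\sigma(o,m(x,y,o))\le4\varepsilon.$$
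So the nonempty closed sets $E\cap B_\sigma(o,s+\varepsilon)$, for $E\in\mathcal E$ and $\varepsilon>0$, form a Cauchy filter base. Its limit $(y_j)$ lies in all the limit sets. But the definition of $D_j$ gives $C_j\in\mathcal F_j$ with $d(y_j,C_j)\ge D_j$, a contradiction. ∎

**Lemma 5.3.** *For all $k,t$ there are $b,r_0$ such that $\mathcal N_t(H(S))$ is $(b,r)$-thin whenever $|S|\le k$ and $r\ge r_0$.*

*Proof.* Suppose not. Then for every $N$, and for arbitrarily large $r$, some such set contains $N$ points with pairwise distances in $(r,4r]$.

Choose $\Pi$ approximating $S$ and the auxiliary points used to express these $N$ points. Up to an error independent of $r$, the $N$ points are then images of points $\zeta_1,\dots,\zeta_N$ in the hull of some $s_1,\dots,s_k\in\Pi$.

Every hyperplane crossing this hull separates $s_1$ from some $s_i$. As in Section 4, Dilworth's theorem embeds the hull isometrically in $(\mathbb Z^{k\nu},\ell^1)$. If $N$ is large in terms of $j$, repeated use of the Erdős–Szekeres theorem gives a subsequence of length $j$ that is monotone in every coordinate. Distances add along this subsequence, so the median of any three of its terms is the middle one.

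For each $j$, choose $N$ in this way and then choose $r=r_j\ge j$ sufficiently large. We obtain $z^j_1,\dots,z^j_j\in G$ with pairwise distances in $(r_j,4r_j]$ and
$$d\big(m(z^j_1,z^j_i,z^j_{i+1}),z^j_i\big)\le r_j/j\qquad(i<j).$$
In a cone with base points $z^j_1$ and scales $r_j$, these give an infinite sequence $(z_i)$ with pairwise distances in $[1,4]$ and
$$\sigma(z_1,z_{i+1})=\sigma(z_1,z_i)+\sigma(z_i,z_{i+1}).$$
By (F3) the left side is bounded and the increments are bounded away from zero. This is impossible. ∎

For $\mu\in\operatorname{Prob}(G)$ define
$$\operatorname{Core}(\mu)=\bigcap\{\mathcal N_\kappa(C):C\in\mathcal C,\ \mu(C)>15/16\}.$$

**Lemma 5.4.** *There are $b,r_0$ such that $\operatorname{Core}(\mu)$ is $(b,r)$-thin for all $\mu$ and all $r\ge r_0$.*

*Proof.* The constants $c_1,c_2,c_3$ below depend only on $(G,d,m)$.

*Step 1.* Let $z\in G$ and $C\in\mathcal C$. The set $C$ and the sets $H(\{z,y\})$, for $y\in C$, pairwise intersect. Let $g$ lie within $\kappa$ of all of them. By Lemma 5.1(c), $m(z,y,g)\approx g$ for all $y\in C$. By (8), there is $c_1$ such that every point $u=m(z,g,x)$, for $x\in G$, satisfies
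$$C\subseteq\Sigma(z,u):=\{y\in G:d(m(z,u,y),u)\le c_1\}.$$

*Step 2.* There is $c_2$ such that, if $z\in\operatorname{Core}(\mu)$ and $u$ is any point with $d(z,u)>c_2$, then $\mu(\Sigma(z,u))\le15/16$.

Indeed, suppose the measure is larger. Some finite $S\subseteq\Sigma(z,u)$ has $\mu(S)>15/16$, so $z\in\mathcal N_\kappa(H(S))$. Put $f(y)=m(z,u,y)$. By (7),
$$f(m(y,y',x))\approx m(f(y),f(y'),x).$$
Applying this $\nu$ times gives $f(y)\approx u$ for all $y\in H(S)$. Hence $z\approx f(z)\approx u$.

*Step 3.* There is $c_3$ such that, if $C\in\mathcal C$ and $d(z,C)>c_3$, then $C\subseteq\Sigma(z,u)$ for some $u$ with $c_2<d(z,u)\le c_3$.

To see this, let $x$ in Step 1 move along a geodesic from $z$ to $g$. Then $u=m(z,g,x)$ moves in steps of size at most $K$ from a point $\approx z$ to a point $\approx g$. Also $d(z,g)\ge d(z,C)-\kappa$. If $c_3$ is large enough, the first $u$ with $d(z,u)>c_2$ exists and has the required properties.

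*Step 4.* Choose $k$ with $|B(1,c_3)|(15/16)^k\le1/2$. Let $S$ consist of $k$ independent samples from $\mu$. By Steps 2 and 3 and a union bound over $u$, each $z\in\operatorname{Core}(\mu)$ lies in $\mathcal N_{c_3}(H(S))$ with probability at least $1/2$.

Thus every finite subset of the core has at least half of its points in $\mathcal N_{c_3}(H(S))$ for some $S$ with $|S|\le k$. Apply Lemma 5.3 and double $b$. ∎

### 5.3. Moving towards the core

**Proposition 5.5.** *There is $L$ such that, for every integer $T\ge2$, there is an equivariant Borel map $q\colon G\times\operatorname{Prob}(G)\to G$ with $\sup d(v,q(v,\mu))<\infty$ and the following properties. Whenever $\|\mu-\mu'\|_1\le1/(4T)$:*

* *(a) if $d(v,v')\le1$, then $d(q(v,\mu),q(v',\mu'))\le L$;*
* *(b) if $d(v,v')\le T/2-1$, then $q(v',\mu')\in\operatorname{Core}\big(\tfrac12(\delta_v+\mu)\big)$.*

*Proof.* Put
$$\mathcal F(v,\mu)=\{C\in\mathcal C:d(v,C)+4T\mu(G\setminus C)\le T\}.$$
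Form $\mathcal F^+(v,\mu)$ by adding every $C\in\mathcal C$ that contains $v$ and meets all members of $\mathcal F(v,\mu)$. Members of $\mathcal F(v,\mu)$ have measure at least $3/4$, so the members of $\mathcal F^+(v,\mu)$ pairwise intersect.

Fix an enumeration of $G$. Let $q(v,\mu)=vg$, where $g$ is the first element such that $vg$ is within $\kappa$ of every member of $\mathcal F^+(v,\mu)$. It exists by Lemma 5.2. The map $q$ is equivariant, and it is Borel because $\mathcal C$ is countable. Since $H(B(v,T))\in\mathcal F^+(v,\mu)$, we have $d(v,q(v,\mu))\le K'(T+1)+\kappa$.

(a) Write $q=q(v,\mu)$ and $q'=q(v',\mu')$. Let $C\in\mathcal F(v,\mu)$ and put $C'=H(\mathcal N_2(C))$. We claim that $C'\in\mathcal F^+(v',\mu')$.

* If $v\notin C$, then $d(v',C')\le d(v,C)-1$ and $4T\mu'(G\setminus C')\le4T\mu(G\setminus C)+1$. So $C'\in\mathcal F(v',\mu')$.
* If $v\in C$, then $v'\in C'$ and $\mu'(C')>1/4$. So $C'$ meets every member of $\mathcal F(v',\mu')$.

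By the claim and Lemma 5.1(b), $q'$ lies within $c=\kappa+3K'$ of every member of $\mathcal F(v,\mu)$. Therefore
$$H(\{v\}\cup B(q',c))\in\mathcal F^+(v,\mu).$$
Lemma 5.1(c) now gives $m(v,q',q)\approx q$. Symmetrically, $m(v',q,q')\approx q'$. Since $d(v,v')\le1$, we get $q\approx q'$. None of these constants depends on $T$.

(b) Let $C\in\mathcal C$ have measure greater than $15/16$ for $\frac12(\delta_v+\mu)$. Then $v\in C$ and $\mu(G\setminus C)<1/8$. Hence
$$d(v',C)+4T\mu'(G\setminus C)\le(T/2-1)+(T/2+1)=T.$$
So $C\in\mathcal F(v',\mu')$, and $q(v',\mu')\in\mathcal N_\kappa(C)$. ∎

### 5.4. Completion of the proof

Let $\Gamma\le G$ act topologically amenably on a σ-compact Polish space $Z_0$. Choose representatives $t$ for $G/\Gamma$, including $1$, and form the induced $G$-space
$$Z=G\times_\Gamma Z_0=\bigsqcup_t tZ_0.$$
Its orbit relation restricts on $Z_0$ to that of $\Gamma$. We show that every compact $A\subseteq Z_0$ satisfies the hypothesis of Theorem 3.2.

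Given $N$, put $T=2N+2$, $F=B(1,N)$ and $\varepsilon=1/(8T)$. There is a Borel map $\eta\colon Z\to\operatorname{Prob}(G)$ satisfying (1). To obtain it, write each $g\in F$ as $t\gamma$, apply amenability to the finitely many $\gamma\in\Gamma$ that occur, and extend by $\eta(tz)=t\eta(z)$.

Define
$$\mu_{v,\xi}=v\,\eta(v^{-1}\xi),\qquad p(v,\xi)=q(v,\mu_{v,\xi}).$$
The map $p$ is Borel and equivariant, and $d(v,p(v,\xi))$ is bounded.

Suppose $z=v^{-1}\xi\in A$. Each $u\in B(v,N)$ equals $vg^{-1}$ for some $g\in F$, and
$$\|\mu_{u,\xi}-\mu_{v,\xi}\|_1=\|\eta(gz)-g\eta(z)\|_1\le\varepsilon.$$
So any two of these measures are within $1/(4T)$ of each other.

Applying Proposition 5.5(a) along a geodesic from $v$ to $u$ gives hypothesis (a) of Theorem 3.2. By Proposition 5.5(b), all the points $p(u,\xi)$ with $u\in B(v,N)$ lie in a single core. Lemma 5.4 then gives hypothesis (b). The constants $L,b,r_0$ do not depend on $N$, so $\operatorname{asdim}_B(A)<\infty$.

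Taking $\Gamma=G$ and $A=Z_0$ proves part 1.

For part 2, write $Z_0$ as an increasing union of compact sets $A_j$. Define $\rho_j$ on $Z_0$ to be the Schreier metric of $Z$ on $A_j\times A_j$, and $\infty$ on all other pairs of distinct points. These metrics decrease and have finite Borel asymptotic dimension. The union $\bigcup_jE_{\rho_j}$ is the orbit relation of $\Gamma$, which is therefore hyperfinite by (F1). ∎

## 6. Proof of Theorem C

Let $\mathsf G=\mathsf{NAK}$ be an Iwasawa decomposition with $\mathsf{NA}\subseteq\mathsf P$. Let $\mathcal X=\mathsf G/\mathsf K$ be the symmetric space, with base point $o$. The orbit map $\Gamma\to\mathcal X$ is a quasi-isometry, and $\mathcal X$ has finite asymptotic dimension [CG]. So Theorem 3.2 applies to $\Gamma$.

Choose a unit-speed ray $a_to$, where $(a_t)$ is a one-parameter subgroup of $\mathsf A$ pointing into the open positive Weyl chamber. Its endpoint $\xi_0$ has stabilizer $\mathsf P$, and we identify $\mathsf G/\mathsf P$ with $\mathsf G\xi_0$. Let $\Phi_T(x,\xi)$ be the point at distance $T$ along the ray from $x$ to $\xi$. This map is continuous and equivariant. It is 1-Lipschitz in $x$ because $\mathcal X$ is CAT(0).

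For $n\in\mathsf N$ and $a\in\mathsf A$ we have $\Phi_T(nao,\xi_0)=naa_To$. The distance from this point to the flat $\mathsf Ao$ is at most
$$d(naa_To,aa_To)=d\big(a_{-T}(a^{-1}na)a_To,\,o\big).$$
This tends to $0$ as $T\to\infty$, uniformly for $nao$ in a bounded set. The group $\mathsf G$ acts transitively on $\mathcal X\times\mathsf G/\mathsf P$. So for each $D$ there is $T$ such that every set $\Phi_T(B(x,D),\xi)$ lies within distance $1$ of a maximal flat.

Let $p(1,\xi)$ be an element $\gamma\in\Gamma$ minimizing $d(\gamma o,\Phi_T(o,\xi))$, with ties broken by a fixed enumeration. Put $p(v,\xi)=v\,p(1,v^{-1}\xi)$. This map is Borel and equivariant, and $d(v,p(v,\xi))$ is bounded.

The distance from $p(v,\xi)o$ to $\Phi_T(vo,\xi)$ is bounded independently of $T$. Hence hypothesis (a) of Theorem 3.2 holds with $L$ independent of $T$.

Given $N$, take $T$ large. Then $p(B(v,N),\xi)o$ lies in a neighbourhood of a maximal flat whose radius does not depend on $N$. Euclidean volume comparison gives hypothesis (b), with $b,r_0$ independent of $N$. Theorem 3.2 and (F1) finish the proof. ∎
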